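\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\KdV}{\operatorname{KdV}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eop}{\hfill$\Box$\par\vspace{3mm}}

\begin{document}
\title{Dubrovin's universality conjecture for Hamiltonian systems, lattices and water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
B. Dubrovin conjectured that the breaking of a weakly dispersive wave is described by one special unbounded solution of KdV, the pole-free solution of the fourth-order Painlev\'e equation $P_I^2$. We prove the version of this conjecture for hyperbolic systems, with the predicted error $O(\e^{4/7})$. The result covers Hamiltonian systems with any number of components and stable nondegenerate third-order dispersion, defocusing Schr\"odinger equations with general nonlinearity, and Fermi--Pasta--Ulam chains. We also prove that the same law governs the shallow water limit of the Euler equations with a free surface. No integrability, analyticity or smallness is assumed, and existence of the solutions beyond the breaking time is part of the result.

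\vspace{0.3cm}
\noindent{\em Mathematics Subject Classification 2020:} 35B25, 35Q53, 35Q55, 37K60, 76B15

\vspace{0.1cm}
\noindent{\em Keywords:} gradient catastrophe, small dispersion, unbounded solutions of KdV, Painlev\'e equations, water waves
\end{abstract}

\section{Introduction}

The aim of this paper is to describe, for small $\e>0$, the solutions of
\begin{gather}
u_t+A(u)u_x+\e^2\mathcal{N}[u]+\e^4\cR_\e[u]=0,\qquad u|_{t=t_0}=u_0,\label{sys}\\
\mathcal{N}[u]:=B(u)u_{xxx}+B_1(u)(u_x,u_{xx})+B_2(u)(u_x,u_x,u_x),\nonumber
\end{gather}
at the moment when the solution of the limiting problem
\begin{equation}\label{hyp}
u^0_t+A(u^0)u^0_x=0,\qquad u^0|_{t=t_0}=u_0
\end{equation}
breaks. Here $x\in\R$, the function $u$ takes values in an open set $\Omega\subseteq\R^n$, the coefficients are smooth, $B_1(u)$ and $B_2(u)$ are multilinear, and $A(u)$ has $n$ distinct real eigenvalues. The term $\cR_\e$ collects corrections of higher order and may be nonlocal.

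Dubrovin \cite{Du1} conjectured that for a Hamiltonian perturbation of a single equation the answer depends neither on the equation nor on the data. It should be given by the smooth real solution $U(T,X)$ of the equation $P_I^2$,
\begin{equation}\label{PI2}
S[U]:=X-TU+\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}=0,
\end{equation}
which behaves like $\mp(6|X|)^{1/3}$ as $X\to\pm\infty$ and also satisfies
\begin{equation}\label{KdV}
\KdV(U):=U_T+UU_X+\tfrac1{12}U_{XXX}=0 .
\end{equation}
Kappeler, Perry, Shubin, and Topalov \cite{KPST} point to this conjecture as a reason to study growing solutions of KdV. It was extended to systems and lattices in \cite{Du2}, and to general two-component Hamiltonian systems in the Main Conjecture of Dubrovin, Grava, Klein, and Moro \cite{DGKM}. These extensions are our subject.

We place the catastrophe at the origin, so that $t_0<0$. We say that $u_0$ \emph{breaks generically} if the solution of \eqref{hyp} has the following two properties.
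\begin{itemize}
\item[(G1)] $u^0$ is smooth on $([t_0,0]\times\R)\setminus\{(0,0)\}$ and takes values in a compact subset of $\Omega$. Each of its derivatives of positive order is bounded in $L^2(|x|\ge1)$, uniformly in $t$.
\item[(G2)] There are smooth functions $\phi(t,y)$, $\Psi(t,y)$ near $(0,0)$ such that $u^0(t,\phi(t,y))=\Psi(t,y)$ for $t<0$ and, at $(0,0)$,
\[
\phi=\phi_y=\phi_{yy}=0,\qquad\phi_{ty}=1,\qquad\kappa:=-\phi_{yyy}>0,\qquad\Psi_y\ne0 .
\]
\end{itemize}
This is the usual nondegenerate cusp (cf. \cite{Al1,DGKM}); the condition $\phi_{ty}=1$ fixes the scale of $y$. For $n=2$ one can take for $y$ the Riemann invariant that breaks. For any $n$, examples are given by genuinely nonlinear simple waves in which the slope of the characteristic speed has a unique, nondegenerate, negative minimum.

Let $u_c$, $\lambda_c$, and $r$ be the values of $\Psi$, $\phi_t$, and $\Psi_y$ at $(0,0)$. By \eqref{hyp},
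\begin{equation}\label{blow}
\phi_y\Psi_t+(A(\Psi)-\phi_t)\Psi_y=0\qquad(t\le0),
\end{equation}
so that $A(u_c)r=\lambda_cr$. Let $\ell$ be the corresponding left eigenvector with $\ell r=1$, and put $\mu:=\ell B(u_c)r$. If $\mu\ne0$ we define, using the real seventh root,
\begin{equation}\label{q}
\alpha:=\Big(\frac{12\mu\e^2}{\kappa^2}\Big)^{1/7},\qquad
q(t,x):=\alpha\,U\Big(\frac{t}{\kappa\alpha^2},\frac{x-\lambda_ct}{\kappa\alpha^3}\Big).
\end{equation}
Throughout the paper $R\ge1$ is an arbitrary fixed number, $I_\e:=[t_0,R\e^{4/7}]$, and $H^\infty:=\bigcap_kH^k(\R)$. Constants may depend on $R$ but not on $\e$. We say that a family of functions $u$ on $I_\e\times\R$ has the \emph{universal critical behavior} if
\begin{align}
|u-u^0|&\le C\e^2(|t|+\e^{4/7})^{-3}&&\text{for } t_0\le t<0,\ x\in\R,\label{outer}\\
|u-u_c-q\,r|&\le C\e^{4/7}&&\text{for } |t|\le R\e^{4/7},\ |x-\lambda_ct|\le R\e^{6/7}.\label{inner}
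\end{align}

Our first result concerns the Hamiltonian systems
\begin{equation}\label{ham}
u_t+J\p_x\frac{\delta H}{\delta u}=0,\qquad H=\int\Big(f(u)+\frac{\e^2}2\,Q(u)u_x\cdot u_x\Big)dx,
\end{equation}
where $J$ is a constant invertible symmetric matrix and $Q(u)$ is symmetric. They have the form \eqref{sys} with $A=Jf''$, $B=-JQ$, and $\cR_\e=0$. We assume that one of the following conditions holds on $\Omega$.
\begin{itemize}
\item[(H1)] For every $\xi\in\R$ the eigenvalues of $A-\xi^2B$ are real and distinct, and the eigenvalues of $B$ are real, distinct, and nonzero.
\item[(H2)] $u=(\rho,v)$, $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $Q=\diag(K(\rho),0)$, and $f_{\rho\rho},f_{vv},K>0$.
\end{itemize}

\begin{Th}\label{Th:ham}
Assume that (H1) or (H2) holds, that $u_0$ breaks generically, and that $\mu\ne0$. Then for all small $\e$ the system \eqref{ham} has a unique solution $u\in u_0+C^1(I_\e,H^\infty)$ with $u(t_0)=u_0$, and this solution has the universal critical behavior.
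\end{Th}

\begin{Rem}
For $n=2$ and $J$ antidiagonal, Theorem \ref{Th:ham} gives the three parts of the Main Conjecture of \cite{DGKM} in the hyperbolic case, under (H1) or (H2). In this setting (H1) says that $f_{11},f_{22},Q_{11},Q_{22}$ are nonzero and of one sign and that $\det Q\ne0$. Some condition of this kind is to be expected: if $A-\xi^2B$ has a nonreal eigenvalue, then constant states are linearly unstable with a growth rate of order $1/\e$. We do not treat the remaining borderline cases, nor the elliptic part of that conjecture.
\end{Rem}

Under (H2) one always has $\mu\neq0$. This case contains the Euler--Korteweg and Boussinesq systems. With $f=\frac12\rho v^2+\Phi(\rho)$ and $K=1/(4\rho)$ it contains all defocusing Schr\"odinger equations
\[
i\e\psi_t+\tfrac{\e^2}2\psi_{xx}=\Phi'(|\psi|^2)\psi,\qquad\Phi''>0,
\]
written in the variables $\rho=|\psi|^2>0$ and $v=\e\operatorname{Im}(\psi_x/\psi)$.

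Next consider the Fermi--Pasta--Ulam chain
\begin{equation}\label{FPU}
\e\dot\rho_j=v_{j+1}-v_j,\qquad\e\dot v_j=\Phi'(\rho_j)-\Phi'(\rho_{j-1}),\qquad j\in\mathbb{Z},
\end{equation}
where $\Phi$ is smooth and $\Phi''>0$ on an open interval. The Toda lattice is a special case. We regard $\rho_j$ and $v_j$ as the values of the two components of $u=(\rho,v)$ at $x=\e j+\e/2$ and $x=\e j$ respectively. The limiting system is $\rho_t=v_x$, $v_t=\Phi'(\rho)_x$.

\begin{Th}\label{Th:FPU}
If $u_0$ breaks generically, then for all small $\e$ the solution of \eqref{FPU} with data sampled from $u_0$ exists on $I_\e$. It satisfies \eqref{outer}--\eqref{inner} at the lattice points, with $\mu=\lambda_c/24$.
\end{Th}

Finally consider irrotational gravity waves on an ideal fluid occupying the region $0<y<h(t,x)$, where $\e$ is the ratio of the depth to the wavelength. Let $\varphi$ solve
\begin{equation}\label{Lap}
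\e^2\varphi_{xx}+\varphi_{yy}=0,\qquad\varphi_y|_{y=0}=0,\qquad\p_x(\varphi|_{y=h})=v,
\end{equation}
and put $M_\e[h]v:=\int_0^h\varphi_x\,dy$. In the variables $u=(h,v)$ the Euler equations with a free surface read (see \cite[Chapter 1]{La2})
\begin{equation}\label{WW}
h_t+\p_xM_\e[h]v=0,\qquad
v_t+\p_x\Big(h+\frac{v^2}2-\frac{\e^2}2\,\frac{(h_xv-\p_xM_\e[h]v)^2}{1+\e^2h_x^2}\Big)=0 .
\end{equation}
The limiting system is the shallow water system $h_t+(hv)_x=0$, $v_t+vv_x+h_x=0$ on $\Omega=\{h>0\}$.

\begin{Th}\label{Th:WW}
Assume that $u_0\in(1,0)+H^\infty$ breaks generically for the shallow water system, with $\lambda_c=v_c\pm\sqrt{h_c}$. Then for all small $\e$ the system \eqref{WW} has a solution $u\in u_0+C^1(I_\e,H^\infty)$ with $u(t_0)=u_0$. It has the universal critical behavior with $\mu=\pm h_c^{5/2}/6$, and the slope $\e h_x$ of the surface is $O(\e^{3/7})$ on $I_\e\times\R$.
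\end{Th}

Thus a long wave of arbitrary amplitude does not overturn when the shallow water solution breaks. Its surface is then given by $h=h_c\pm\frac23\sqrt{h_c}\,q+O(\e^{4/7})$.

The three theorems rest on the following one, which needs no Hamiltonian structure. Condition (R), stated in Section \ref{Sec:prelim}, says that $\cR_\e$ obeys the estimates of a differential expression of order five. We write $\Res(u)$ for the left side of the equation in \eqref{sys}.

\begin{Th}\label{Th:as}
Assume that (R) holds, that $u_0$ breaks generically, and that $\mu\ne0$. Then there is a family $u^a$ with the universal critical behavior such that $u^a(t_0)=u_0$ and, for all $i,j,N\geq0$ and $t\in I_\e$,
\[
\|\p_t^i\p_x^j\Res(u^a)(t)\|_{L^2}\le C_{i,j,N}\,\e^N .
\]
This family is admissible in the sense of Section \ref{Sec:prelim}.
\end{Th}

To prove Theorem \ref{Th:as} we replace the cubic root in the expansion of $u^0$ by $q$ and then correct the result infinitely many times. This requires sharp bounds for a linearized system whose coefficients are of size $1/|t|$. The difficulty is that the breaking characteristic family is coupled to all the others at that same size, so that Gronwall's inequality gives an uncontrolled power of $|t|$. But the coupling is also bounded by $|x-\lambda_ct|^{-2/3}$, which is integrable along the other families, and we absorb it by weights. Once the residual is $O(\e^\infty)$, any polynomial loss in $\e$ is harmless. Since $\int_{I_\e}\|u^a_x\|_{L^\infty}dt=O(\log(1/\e))$, it then suffices to have an energy estimate with growth rate $C\|u^a_x\|_{L^\infty}$, whatever the constant $C$.

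\vspace{0.1cm}
\emph{Related work:} The solution $U$ goes back to Gurevich and Pitaevskii \cite{GP}. Its relation to \eqref{PI2}, and formal arguments for its role in wave breaking, are due to Suleimanov \cite{Su} and Kudashev--Suleimanov \cite{KS}. Claeys and Vanlessen \cite{CV1} proved that it exists. The closest earlier results rely on integrability. Claeys and Grava proved \eqref{inner} for KdV \cite{CG1} and for the KdV hierarchy \cite{CG2}, for analytic data with a single hump, and a similar expansion holds for the recurrence coefficients of certain orthogonal polynomials \cite{CV2}. See \cite{GGM} for a recent account which includes the Benjamin--Ono equation. Without integrability, the limit $\e\to0$ was justified on time intervals that end before the catastrophe: in \cite{MR} for generalized KdV equations, in \cite{Gr} for Schr\"odinger equations, and in \cite{AL,Ig} for water waves. The analogous problem with viscosity in place of dispersion was studied by matched expansions in \cite{Il,ChG} and, for systems, in \cite{ACG}.

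Several of our tools are borrowed. Weights along transversal characteristics appear in \cite{Go,Al2}, and gauges of the kind used in Section \ref{Sec:ham} in \cite{CKS,BDD}. The form of the linearized water wave equations is due to Lannes \cite{La1}. The use of Nash--Moser iteration with a loss of powers of $\e$ follows \cite{TZ}.

\section{Preliminaries}\label{Sec:prelim}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2$.

We need bounds for all derivatives of $U$ that are uniform as $T\to-\infty$. We obtain them by constructing $U$ directly; cf. \cite{Cl} for asymptotics obtained by Riemann--Hilbert methods. Let $V(T,X)$ be the real root of $X=TV-V^3/6$. It is unique and smooth for $T^3<\frac98X^2$, and $V_T+VV_X=0$. Put $\varrho:=1+|T|^{1/2}+|X|^{1/3}$. A function $G$ has \emph{order} $\nu$ on a set if $|\p_T^i\p_X^jG|\le C_{ij}\varrho^{\nu-2i-3j}$ there for all $i,j\geq0$.

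\begin{Prop}\label{Prop:U}
Equations \eqref{PI2} and \eqref{KdV} have a common real solution $U\in C^\infty(\R^2)$ such that, for every $T_1>0$,
\begin{itemize}
\item[(a)] $U$ has order $1$ on $\{T\le T_1\}$;
\item[(b)] $U-V$ has order $-6$ on $\{T\le T_1,\ T^3<X^2,\ |T|+|X|\ge1/T_1\}$.
\end{itemize}
\end{Prop}

\emph{Proof.} On $\{T\le-1\}$ the function $V$ has order $1$, $S[V]$ has order $-4$, and $V^2/2-T\ge c\varrho^2$. Define $V_0:=V$ and $V_{j+1}:=V_j-S[V_j]/(V^2/2-T)$. By induction $S[V_j]$ has order $-4-7j$. Asymptotic summation (as in \cite[Proposition 3.5]{Sh}) gives a function $\bar U$ such that $\bar U-V$ has order $-6$ and $S[\bar U]$ has every negative order.

We solve $S[\bar U+Y]=0$ for fixed $T$, in the Hilbert space $\mathcal{Y}$ with the norm $\|Y\|_*^2:=\|Y\|_{H^2}^2+\|\bar UY\|^2$. As a set, $\mathcal{Y}$ does not depend on $T$. The linearization of $S$ satisfies
\begin{equation}\label{coer}
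\langle S'[\bar U]Y,Y\rangle=\int\Big(\frac{Y_{XX}^2}{240}+\frac{\bar UY\,Y_{XX}}{12}+\frac{(\bar UY)^2}2+\Big(\frac{\bar U_{XX}}{24}-T\Big)Y^2\Big)dX .
\end{equation}
As $\frac1{144}<\frac1{120}$, this is at least $c\|Y\|_*^2$ for $T\le-T_0$ and $T_0$ large. The nonlinear part
\[
N(Y)=\tfrac12\bar UY^2+\tfrac16Y^3+\tfrac1{24}(Y_X^2+2YY_{XX})
\]
satisfies $\|N(Y)-N(\tilde Y)\|\le C(\|Y\|_*+\|\tilde Y\|_*)\|Y-\tilde Y\|_*$ on the unit ball. After increasing $T_0$, the Lax--Milgram lemma and the contraction principle give a solution with $\|Y\|_*\le C\|S[\bar U]\|$. By the implicit function theorem $Y\in\mathcal{Y}$ depends smoothly on $T$.

Let $\theta>0$ be a bounded weight with $|\theta'|+|\theta''|\le c_0\theta$, where $c_0$ is small. Commuting $\theta$ with $S'[\bar U]$ changes the form \eqref{coer}, evaluated at $\theta Y$, by at most $Cc_0\|\theta Y\|_*^2$. Moreover $|\langle N(Y),\theta^2Y\rangle|\le C\|Y\|_*\|\theta Y\|_*^2$. Pairing the equation with $\theta^2Y$ thus gives $\|\theta Y\|_*\le C\|\theta S[\bar U]\|$. Apply this to $\theta_k/(1+\tau\theta_k)$, where $\theta_k=(C_k+X^2)^k$ with $C_k$ large, and let $\tau\to0$. It follows that $\|\theta_kY\|_{H^2}=O(|T|^{-k})$ for all $k$. Solving the equation for $Y_{XXXX}$ we get the same decay for all $X$-derivatives. Hence $U:=\bar U+Y$ solves \eqref{PI2} and satisfies the estimates in (a) with $i=0$ for $T\le-T_0$.

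A direct computation shows that for any smooth function $U$
\begin{equation}\label{comp}
\big(\p_T+U\p_X+\tfrac1{12}\p_X^3\big)S[U]=S'[U]\KdV(U).
\end{equation}
In our case $\KdV(U)\in\mathcal{Y}$, because $\KdV(\bar U)$ has order $-8$ and $Y_T\in\mathcal{Y}$. Since \eqref{coer} remains coercive with $U$ in place of $\bar U$, we conclude that $\KdV(U)=0$ for $T\le-T_0$.

By Theorem \ref{Th:BS}, $U$ continues to a solution of \eqref{KdV} for all $T\ge-T_0$, with $\p_X^jU=O(|X|^{1/3-j})$ locally uniformly in $T$. By \eqref{comp}, $S:=S[U]$ solves $S_T=-US_X-\frac1{12}S_{XXX}$ and vanishes at $T=-T_0$. Integration in $T$ improves the bounds $\p_X^jS=O(|X|^{\beta-j})$ from $\beta$ to $\beta-2/3$. They hold for $\beta=1$, so $S$ is a Schwartz function of $X$. Then $\frac{d}{dT}\|S\|^2=\int U_XS^2dX$, and $S\equiv0$. The estimates for the $T$-derivatives in (a) follow from \eqref{KdV}. Finally,
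\[
(U-V)\Big(\tfrac16(U^2+UV+V^2)-T\Big)=-\tfrac1{24}(U_X^2+2UU_{XX})-\tfrac1{240}U_{XXXX}.
\]
The right side has order $-4$. The second factor on the left has order $2$ and is at least $V^2/8-T\ge c\varrho^2$ when $T\le T_1$ and $\varrho$ is large. This proves (b), which is obvious for bounded $\varrho$. \eop

\begin{Rem}
In all our statements $U$ is the function just constructed. It coincides with the solution of \cite{CV1}. Indeed, Theorem \ref{Th:ham} applies to $u_t+6uu_x+\e^2u_{xxx}=0$ with the data $-\operatorname{sech}^2x$, and for this problem \eqref{inner} is proved in \cite{CG1} with the solution of \cite{CV1} in place of $U$.
\end{Rem}

Until the end of Section \ref{Sec:as} we replace $x$ by $x-\lambda_ct$ and $A$ by $A-\lambda_c$, so that $\lambda_c=0$. Put
\[
\delta:=\e^{2/7},\qquad s(t):=(\delta^4+t^2)^{1/4},\qquad d(t,x):=(s^6+x^2)^{1/6}.
\]
For families of smooth functions on $I_\e\times\R$, indexed by small $\e$, we introduce three classes. In each case the estimate is required for all $i,j\ge0$:
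\begin{align*}
g\in\cA^\nu:&\qquad\|\p_t^i\p_x^jg(t)\|\le C_{ij}\,s^{\nu+3/2-3i-3j},\\
g\in\cB^\nu:&\qquad|\p_t^i\p_x^jg|\le C_{ij}\,s^{\nu-3i-3j},\\
g\in\Sigma^\nu:&\qquad|\p_t^i\p_x^jg|\le C_{ij}\,d^{\nu-2i-3j}\quad\text{for }|x|\le1 .
\end{align*}
The classes grow as $\nu$ decreases, and the first two are not affected by our change of frame. One has $\cA^\nu\subseteq\cB^\nu$, $\cA^\nu\cB^{\nu'}\subseteq\cA^{\nu+\nu'}$, and $\Sigma^\nu\Sigma^{\nu'}\subseteq\Sigma^{\nu+\nu'}$. If $\nu<-3/2$, then a function in $\Sigma^\nu$ which is bounded in $L^2(|x|\ge1)$ together with all its derivatives lies in $\cA^\nu$. As $\delta\le s\le d$, multiplication by $\delta^a$ with $a\geq0$ raises $\nu$ by $a$. In particular
\begin{equation}\label{incl}
\e^2\cA^{-5}\subseteq\delta\cA^1,\qquad\e^2\cA^{-13}+\e^4\cA^{-20}\subseteq\delta\cA^{-7},\qquad\e^3\cA^{-17}\subseteq\delta^{1/2}\cA^{-7}.
\end{equation}

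We call $u$ \emph{admissible} if its values lie in a fixed compact subset of $\Omega$ and $u_t,u_x\in\cA^{-2}$. A smooth function of an admissible $u$ lies in $\cB^0$, and its first derivatives lie in $\cA^{-2}$. Our assumption on the remainder in \eqref{sys} and on its linearization is the following.
\begin{itemize}
\item[(R)] If $u$ is admissible and $w\in\cA^{-5}$, then $\cR_\e[u]\in\cA^{-14}$ and $\cR_\e'[u]w\in\cA^{-20}$, with bounds depending only on those for $u$ and $w$.
\end{itemize}

In the region $\mathcal{G}:=\{t^3<\kappa x^2\}$ let $p(t,x)$ be the real root of $x=tp-\kappa p^3/6$. It is obtained from $V$ by the scaling \eqref{q}, and
\begin{equation}\label{pq}
p_t+pp_x=0,\qquad q_t+qq_x+\mu\e^2q_{xxx}=0 .
\end{equation}
By Proposition \ref{Prop:U}, $q\in\Sigma^1$, and $q-p\in\e^2\Sigma^{-6}$ on the part of $\mathcal{G}$ where $|t|^{1/2}+|x|^{1/3}\ge c\delta$, for any $c>0$. For $t\le-\delta^2$ we have $-p_x=(\kappa p^2/2-t)^{-1}\le1/|t|$, while $|q_x|\le C\delta^{-2}$ for the remaining $t\in I_\e$. Therefore
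\begin{equation}\label{slope}
-q_x\le s^{-2}+C\delta^2s^{-4}\qquad(t\in I_\e,\ |x|\le1).
\end{equation}
It is essential below that the coefficient of $s^{-2}$ equals $1$.

\section{Proof of Theorem \ref{Th:as}}\label{Sec:as}

The theorem follows from two lemmas, which are proved afterwards.

\begin{Lemma}\label{Lem:first}
There is an admissible family $u^1$ such that
\begin{itemize}
\item[(a)] $u^1-u_c-qr\in\Sigma^2$, and the derivatives of $u^1$ of positive order are bounded in $L^2(|x|\ge1)$;
\item[(b)] $|u^1-u^0|\le C\e^2s^{-6}$ for $t<0$, and $u^1(t_0)-u_0=O(\e^2)$ in $H^\infty$;
\item[(c)] $\Res(u^1)\in\e^2\cA^{-7}$.
\end{itemize}
\end{Lemma}

\begin{Lemma}\label{Lem:lin}
Let $Lw:=w_t+A(u^1)w_x+(A'(u^1)w)u^1_x+\e^2B(u^1)w_{xxx}$. For any $g\in\cA^{-7}$ and any bounded family $w_0$ in $H^\infty$ there is $w\in\cA^{-5}$ such that $Lw-g\in\delta^{1/2}\cA^{-7}$ and $w(t_0)-w_0=O(\e^2)$ in $H^\infty$.
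\end{Lemma}

\noindent\emph{Proof of Theorem \ref{Th:as}.} If $u-u^1\in\e^2\cA^{-5}$, then $u$ is admissible for small $\e$, and
\begin{equation}\label{close}
\Res'(u)w-Lw\in\delta\cA^{-7}\qquad\text{for }w\in\cA^{-5}.
\end{equation}
Indeed, $u-u^1\in\delta\cA^1$, so replacing $u^1$ by $u$ in $L$ gives an error in $\delta\cA^{-7}$. The other terms of $\Res'(u)w$ lie in $\e^2\cA^{-13}+\e^4\cA^{-20}$, and \eqref{incl} applies.

Put $\tau_j:=\e^2\delta^{(j-1)/2}$. Suppose that
\[
u^j-u^1\in\e^2\cA^{-5},\qquad\Res(u^j)\in\tau_j\cA^{-7},\qquad u^j(t_0)-u_0=O(\tau_j)\text{ in }H^\infty,
\]
as is the case for $j=1$. Apply Lemma \ref{Lem:lin} to $g=-\Res(u^j)/\tau_j$ and $w_0=(u_0-u^j(t_0))/\tau_j$, and set $u^{j+1}:=u^j+\tau_jw$. By \eqref{close},
\[
\Res(u^{j+1})=\Res(u^j)+\tau_j\int_0^1\Res'(u^j+\theta\tau_jw)w\,d\theta\in\tau_{j+1}\cA^{-7},
\]
so the three properties hold for $j+1$.

Choose $\e_j\downarrow0$, $j\geq2$, such that for $\e\le\e_j$ the first $j$ seminorms of $\e^{-2}(u^j-u^2)$ in $\cA^{-5}$ are at most $1$, and those of $\Res(u^j)$ in $\cA^{-7}$ and of $u^j(t_0)-u_0$ in $H^\infty$ are at most $\delta^{j/2}$. For $\e_{j+1}<\e\le\e_j$ let $u^a:=u^j+u_0-u^j(t_0)$. Then $u^a(t_0)=u_0$, $u^a-u^1\in\e^2\cA^{-5}$, and all derivatives of $\Res(u^a)$ are $O(\e^\infty)$ in $L^2$. In particular $|u^a-u^1|\le C\e^2s^{-5}\le C\delta^2$. Now \eqref{inner} and \eqref{outer} follow from parts (a) and (b) of Lemma \ref{Lem:first}. \eop

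\noindent\emph{Proof of Lemma \ref{Lem:first}.} Put $A_c:=A(u_c)$, $r_*:=(A'(u_c)r)r$, $a:=\frac12\Psi_{yy}(0,0)$, and $e:=\Psi_t(0,0)$. There is a vector $b$ such that
\begin{equation}\label{alg}
A_cr=0,\qquad2A_ca+r_*=r,\qquad A_cb+B(u_c)r=\mu r .
\end{equation}
The second identity is the $y$-derivative of \eqref{blow} at the origin. The third can be solved for $b$ because $\ell$ annihilates $\mu r-B(u_c)r$. Note that $\ell r_*=1$.

The function $\tau^{-3}\phi(\tau^2t,\tau y)$ is smooth in $(\tau,t,y)$ and equals $ty-\kappa y^3/6$ for $\tau=0$. Apply the implicit function theorem on the compact set $\overline{\mathcal{G}}\cap\{|t|^{1/2}+|x|^{1/3}=1\}$ and scale back. We obtain a solution $y(t,x)$ of $\phi(t,y)=x$ in the part of $\mathcal{G}$ near the origin, with
\begin{equation}\label{y}
|\p_t^i\p_x^j(y-p)|\le C_{ij}(|t|^{1/2}+|x|^{1/3})^{2-2i-3j}.
\end{equation}
For $t<0$ we have $u^0=\Psi(t,y(t,x))$. We extend $u^0$ to the points of $\mathcal{G}$ with $0<t\le R\delta^2$. Near $x=0$ we use this formula, away from $x=0$ we use any smooth extension with the bounds (G1), and we join the two by a fixed partition of unity in $x$. The left side of \eqref{blow} vanishes to infinite order at $t=0$. Hence the extension solves \eqref{hyp} up to $O(\delta^\infty)$, with all derivatives, wherever $|t|^{1/2}+|x|^{1/3}\ge c\delta$.

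Let $\chi(t,x):=\chi_0(t/\delta^2,x/\delta^3)$, where $\chi_0\in C_0^\infty(\R^2)$ equals $1$ near the compact set $\{t\le R\}\setminus\mathcal{G}$. Let $\chi_1\in C_0^\infty(-2,2)$ satisfy $0\le\chi_1\le1$ and equal $1$ on $[-1,1]$. Define
\begin{gather*}
u_q:=u_c+qr+q^2a+te+\e^2q_{xx}b,\qquad u_p:=u_c+pr+p^2a+te,\\
u^1:=(1-\chi)u^0+\chi_1(x)\big(u_q-(1-\chi)u_p\big).
\end{gather*}
For $|x|\le1$, \eqref{y} and Taylor's formula for $\Psi$ give
\begin{equation}\label{u1}
u^1-u_q=(1-\chi)(u^0-u_p)=g_2r+g_3,\qquad g_2\in\Sigma^2\text{ scalar},\quad g_3\in\Sigma^3 .
\end{equation}
Off the support of $\chi$ we have $u^1=u^0+\chi_1\omega$, where
\[
\omega:=(q-p)r+(q^2-p^2)a+\e^2q_{xx}b\in(q-p)r+\e^2\Sigma^{-5}.
\]
On $1\le|x|\le2$ all derivatives of $\omega$ are $O(\e^2)$. Admissibility, (a), and (b) follow.

By (R), $\e^4\cR_\e[u^1]\in\e^2\cA^{-7}$. The rest of the residual is $O(\e^2)$ in $L^2(|x|\ge1)$ with all derivatives. It remains to compute it for $|x|\le1$ modulo $\e^2\Sigma^{-7}$, which we indicate by $\equiv$. By (a), $\e^2\mathcal{N}[u^1]\equiv\e^2q_{xxx}B(u_c)r$.

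On the support of $\chi$ the function $d$ is comparable to $\delta$, so that $\e^2\Sigma^{-7}=\Sigma^0$ there. From \eqref{u1} and $A_cr=0$ we get
\[
u^1_t+A(u^1)u^1_x\equiv q_tr+qq_x(2A_ca+r_*)+\e^2q_{xxx}A_cb .
\]
Off the support of $\chi$ we use the equation for $u^0$ and $u^0_x\in p_xr+\Sigma^{-1}$, and obtain
\begin{align*}
u^1_t+A(u^1)u^1_x&\equiv\omega_t+A_c\omega_x+(A(u^1)-A_c)\omega_x+(A(u^1)-A(u^0))u^0_x\\
&\equiv(q-p)_tr+A_c\omega_x+q(q-p)_xr_*+(q-p)p_xr_*\\
&=(q-p)_tr+(qq_x-pp_x)(2A_ca+r_*)+\e^2q_{xxx}A_cb .
\end{align*}
In both cases the sum of the last expression and $\e^2q_{xxx}B(u_c)r$ vanishes by \eqref{alg} and \eqref{pq}. This proves (c). \eop

\noindent\emph{Proof of Lemma \ref{Lem:lin}.} Let $P(t,x)$ be a smooth matrix of unit right eigenvectors of $A(u^1)$. Write $P^{-1}A(u^1)P=\Lambda=\diag(\lambda_1,\dots,\lambda_n)$, where $\lambda_1$ is the eigenvalue that vanishes at $u_c$. Put $\tilde B:=P^{-1}B(u^1)P$, let $D$ be the diagonal part of $\tilde B$, and define the matrix $E\in\cB^{-2}$ by
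\[
Ez:=(P^{-1}P_t+\Lambda P^{-1}P_x)z+P^{-1}(A'(u^1)Pz)u^1_x .
\]
The matrices $E$ and $\Lambda_x$ are bounded for $|x|\ge1$. For $|x|\le1$, Lemma \ref{Lem:first}(a) gives $u^1_t=O(d^{-1})$, $\lambda_1=O(d)$, and $u^1_x=q_xr+O(d^{-1})$. Together with $\ell r_*=1$ this yields
\begin{equation}\label{E}
|E|+|\Lambda_x|\le Cd^{-2},\qquad E_{11}=q_x+O(s^{-1}),\qquad\p_x\lambda_1=q_x+O(s^{-1}).
\end{equation}
Let $z$ be the solution of the linear parabolic problem
\begin{equation}\label{model}
z_t+\Lambda z_x+Ez+\e^2Dz_{xxx}+\e^3z_{xxxx}=P^{-1}g,\qquad z(t_0)=P^{-1}w_0 .
\end{equation}
The fourth-order term is artificial. It allows the entries of $D$ to change sign. We claim that
\begin{equation}\label{claim}
\|\p_x^kz(t)\|\le C_ks^{-7/2-3k}\qquad(k\ge0).
\end{equation}
Assume this for the orders below $k$. Then $Z:=\p_x^kz$ satisfies
\[
Z_t+\Lambda Z_x+(E+k\Lambda_x)Z+\e^2\sum_{i=0}^3\binom ki(\p_x^iD)\p_x^{3-i}Z+\e^3Z_{xxxx}=g_k,
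\]
with $\|g_k\|\le Cs^{-11/2-3k}$. We use the energy $\cE:=\sum_j\int m_jZ_j^2dx$, where $m_1:=1$ and, for $j\ge2$,
\[
m_j:=1-C_*\,\sigma_j\int_0^xd(t,x')^{-2}\chi_1(x'/x_0)\,dx',\qquad\sigma_j:=\operatorname{sign}\lambda_j(u_c).
\]
The constant $C_*$ is chosen below. Since $d^{-2}\le|x|^{-2/3}$, we can then take $x_0>0$ so small that $\frac12\le m_j\le\frac32$. One has $|\p_tm_j|\le Cs^{-1}$ and $|\p_x^im_j|\le Cs^{1-3i}$ for $i\ge1$.

Integrating by parts and using $\|Z_x\|^2\le\|Z\|\|Z_{xx}\|$, we see that the terms with $\e^2$ and $\e^3$ contribute to $\frac12\dot\cE$ at most
\[
C\e^2s^{-2}\|Z\|\|Z_{xx}\|+C(\e^2s^{-8}+\e^3s^{-12})\|Z\|^2-\tfrac14\e^3\|Z_{xx}\|^2\le C\delta^2s^{-4}\|Z\|^2 .
\]
The terms with $\Lambda$ and $E$ contribute the integral of
\begin{equation}\label{dens}
\sum_j\Big(\tfrac12\big(\p_tm_j+\p_x(\lambda_jm_j)\big)Z_j^2-m_jZ_j\big((E+k\Lambda_x)Z\big)_j\Big).
\end{equation}
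There are $c_0,t_1>0$ such that $\sigma_j\lambda_j\ge c_0$ for $j\geq2$ and $|t|,|x|\le t_1$, and we require $x_0\le t_1$. If $|t|\ge t_1$ or $|x|\ge x_0$, then \eqref{dens} is at most $Cs^{-1}|Z|^2$. Otherwise, with $Z':=(Z_2,\dots,Z_n)$, \eqref{E} shows that it is at most
\[
-(k+\tfrac12)q_xZ_1^2+C_1d^{-2}\big(|Z_1||Z'|+|Z'|^2\big)-\tfrac12c_0C_*d^{-2}|Z'|^2+Cs^{-1}|Z|^2,
\]
where $C_1$ does not depend on $C_*$ or $x_0$. Take $C_*:=(2C_1+C_1^2)/c_0$. The two middle terms then add up to at most $\frac12s^{-2}Z_1^2$. By \eqref{slope} we arrive at
\[
\tfrac12\dot\cE\le\big((k+1)s^{-2}+C(s^{-1}+\delta^2s^{-4})\big)\cE+Cs^{-11/2-3k}\cE^{1/2}.
\]
The integral of $s^{-1}+\delta^2s^{-4}$ over $I_\e$ is bounded, and for $t'\le t$ in $I_\e$
\[
\exp\int_{t'}^ts^{-2}d\tau=\frac{s(t')^2-t'}{s(t)^2-t}\le C\,\frac{s(t')^2}{s(t)^2}.
\]
Gronwall's inequality therefore gives
\[
\|Z(t)\|\le Cs^{-2k-2}\Big(1+\int_{t_0}^ts(t')^{-7/2-k}dt'\Big)\le Cs^{-7/2-3k}.
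\]
This proves \eqref{claim}. The time derivatives are estimated successively from \eqref{model}, and we get $z\in\cA^{-5}$ and $z_t+\Lambda z_x\in\cA^{-7}$.

It remains to restore the off-diagonal part of $\tilde B$. The $\lambda_j$ are distinct, so there is an off-diagonal matrix $N$, locally a smooth function of $u^1$, with $\tilde B+[\Lambda,N]=D$. Put $w:=P(z+\e^2Nz_{xx})\in\cA^{-5}$. Since
\[
(\p_t+\Lambda\p_x)(Nz_{xx})\in N\p_x^2(z_t+\Lambda z_x)+[\Lambda,N]z_{xxx}+\cA^{-13}=[\Lambda,N]z_{xxx}+\cA^{-13},
\]
we obtain
\[
P^{-1}Lw\in z_t+\Lambda z_x+Ez+\e^2Dz_{xxx}+\e^2\cA^{-13}+\e^4\cA^{-20}.
\]
As $z_{xxxx}\in\cA^{-17}$, the lemma follows from \eqref{model} and \eqref{incl}. \eop

\section{Proof of Theorem \ref{Th:ham} and Theorem \ref{Th:FPU}}\label{Sec:ham}

We return to the original frame. To compare $u^a$ with an exact solution we use the \emph{fast variables} $t/\e$ and $x/\e$, denoted again by $t$ and $x$. In these variables \eqref{ham}, \eqref{FPU}, and \eqref{WW} have $\e=1$, and the time interval $I$ has length $O(1/\e)$. With $m(t):=\e s^{-2}$, admissibility gives
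\begin{equation}\label{slow}
|\p_t^i\p_x^ju^a|\le C_{ij}m\quad(i+j\ge1),\qquad c\e\le m\le\e^{3/7},\qquad\int_Im\,dt\le C\log\frac1\e .
\end{equation}
We write $a\lesssim b$ if $a\le C\e^{-N}b$, where $C$ and $N$ may depend on the orders of the norms involved. Put
\[
|w|_k:=\sum_{i\le2}\sup_I\|\p_t^iw\|_{H^k},\qquad[g]_k:=\sum_{i\le1}\sup_I\|\p_t^ig\|_{H^k},\qquad F(w):=\Res(u^a+w).
\]
We fix a sufficiently large integer $k_0$ and consider $u=u^a+w$ with $|w|_{2k_0}\le\e^2$. The finitely many derivatives of $u$ that enter the energies below are then $O(m)$. When we say that a coefficient is $O(m)$, we mean that this also holds for those of its derivatives that are used.

\vspace{2mm}
\noindent\emph{Proof of Theorem \ref{Th:ham}.} We verify the hypotheses of Lemma \ref{Lem:NM}. The estimates \eqref{N1} are the usual ones for products and compositions in Sobolev spaces. Consider the linearized equation $F'(w)z=g$. In case (H1) put $W:=z$ and $\cH:=L^2$. In case (H2) put $W:=(z_1,f_{vv}z_2)$ and $\cH:=H^1\times L^2$. Let $G$ be obtained from $g$ in the same way. By Lemma \ref{Lem:energy} below, for every $k$ there is an energy $\cE_k$, uniformly equivalent to $\|\p_x^kW\|_\cH^2$, such that
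\begin{equation}\label{tri}
\begin{gathered}
\dot\cE_k\le C_km\,\cE_k+G_k\cE_k^{1/2},\\
G_k\lesssim\|\p_x^kG\|_\cH+\sum_{j<k}(1+|w|_{k-j+k_1})\|\p_x^jW\|_\cH,
\end{gathered}
\end{equation}
where $k_1$ does not depend on $k$. If $W$ vanishes initially, then \eqref{slow} and Gronwall's inequality give $\sup_I\cE_k^{1/2}\lesssim\sup_IG_k$. By induction on $k$ and interpolation,
\begin{equation}\label{tame}
\sup_I\|\p_x^kW\|_\cH\lesssim\sum_{j\le k}\sup_I\|\p_x^jG\|_\cH+|w|_{k+k_1}\sup_I\|G\|_\cH .
\end{equation}
To construct $W$, add $\tau\p_x^4W$ to the left side of its equation, which makes it parabolic. The operator defining $\cE_k$ is positive and its commutators with $\p_x$ are bounded. So the new term contributes at most $C\tau\cE_k$ to $\dot\cE_k$, and we may let $\tau\to0$. Expressing $z_t$ and $z_{tt}$ from the equation, we deduce \eqref{N2} from \eqref{tame}.

Lemma \ref{Lem:NM} gives a solution $u=u^a+w$ with $u(t_0)=u_0$ and $|w|\le C\e^2$. It inherits \eqref{outer} and \eqref{inner} from $u^a$.

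If $\tilde u$ is a second solution, then $\tilde u-u$ solves the homogeneous linearized equation in which the second variation of $H$ is averaged over the segment from $u$ to $\tilde u$. As long as $\tilde u-u$ is small, the averaged coefficients have all the properties used in Lemma \ref{Lem:energy}. Hence \eqref{tri} with $k=0$ and a continuity argument give $\tilde u=u$. \eop

\begin{Lemma}\label{Lem:energy}
Under (H1) or (H2) there are energies $\cE_k$ satisfying \eqref{tri}.
\end{Lemma}

\emph{Proof.} The second variation of $H$ is a symmetric operator. It therefore has the form $-\p_xQ\p_x+\Theta\p_x+f''+\Gamma$, where $\Theta$ is antisymmetric and $\Theta,\Gamma=O(m)$. Put $W_k:=\p_x^kW$. We write $\equiv$ for equality up to terms whose norm in $\cH$ is at most $C_km\|W_k\|_\cH+G_k$, with $G_k$ as in \eqref{tri}.

\emph{Case (H1).} Differentiating the equation $k$ times we get
\[
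\p_tW_k+\big(B\p_x^3+\Gamma_2\p_x^2+(A+\Gamma_1)\p_x\big)W_k\equiv0,\qquad\Gamma_2:=(k+2)B_x+J\Theta,
\]
where $\Gamma_1=O(m)$ is real. The matrix $(A-\xi^2B)/(1+\xi^2)$ depends smoothly on $(1+\xi^2)^{-1}\in[0,1]$ and has simple real eigenvalues on this closed interval. If $\ell_j$ is a left eigenvector, then $J\ell_j^{\top}$ is a right one, so we can normalize by $\ell_jJ\ell_j^\top=\pm1$. Let $\cL(t,x,\xi)$ be the matrix with the rows $\ell_j$. It is a real symbol of order $0$, and it differs from its value $\cL_\infty(t,x)$ at $\xi=\infty$ by a symbol of order $-2$. Moreover
\[
\cL\cdot i\xi(A-\xi^2B)=\big(D(i\xi)^3+i\Lambda\big)\cL,
\]
where now $D=\diag(\mu_j)$ consists of the eigenvalues of $B$, and $\Lambda(t,x,\xi)$ is a real diagonal symbol of order $1$. The derivatives of these symbols in $t$ and $x$ are $O(m)$.

Recall that $\Op(a)\Op(b)-\Op(ab)$ is controlled by finitely many seminorms of $\p_\xi a$ and $\p_xb$; see \cite{Sh}. Hence $\Op(\cL)$ is invertible on $L^2$ for small $\e$, and $Z:=\Op(\cL)W_k$ satisfies
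\begin{equation}\label{Z}
Z_t+\big(D\p_x^3+E_2\p_x^2+E_1\p_x+i\Op(\Lambda)\big)Z\equiv0,
\end{equation}
where $E_1,E_2=O(m)$ are real matrices and $E_2=(\cL_\infty\Gamma_2-3D\,\p_x\cL_\infty)\cL_\infty^{-1}$. The columns of $\cL_\infty^{-1}$ are $r_j=\pm J\ell_j^\top$. We have $(\p_x\ell_j)r_j=0$ by the normalization, $\ell_jJ\Theta r_j=0$ by antisymmetry, and $\ell_jB_xr_j=\p_x\mu_j$. Thus the diagonal part of $E_2$ is $(k+2)D_x$.

Let $N_1,N_2=O(m)$ be real matrices. Replacing $Z$ by $(1+N_2\p_x(\p_x^2-C_0)^{-1})Z$ preserves the form of \eqref{Z} and changes $E_2$ into $E_2+[N_2,D]$. Replacing $Z$ next by $(1+N_1(\p_x^2-C_0)^{-1})Z$ leaves $E_2$ unchanged and changes $E_1$ into $E_1+[N_1,D]$. Both substitutions are invertible if the constant $C_0=C_0(k)$ is large. As the $\mu_j$ are distinct, we can in this way make $E_2=(k+2)D_x$ and $E_1$ diagonal. Put
\[
\cE_k:=\sum_j\int\varpi_jZ_j^2\,dx,\qquad\varpi_j:=|\mu_j|^{(2k+1)/3}.
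\]
Integration by parts gives
\[
\int\varpi_jZ_j\big(\mu_jZ_j'''+(k+2)\mu_j'Z_j''\big)=\int\Big(\tfrac32(\varpi_j\mu_j)'-(k+2)\varpi_j\mu_j'\Big)(Z_j')^2+O(m)\|Z_j\|^2,
\]
and the bracket on the right vanishes. The remaining operators in \eqref{Z} are diagonal and of order one, with imaginary symbols whose $x$-derivatives are $O(m)$. They contribute $O(m)\|Z\|^2$, and \eqref{tri} follows.

\emph{Case (H2).} Write $W_k=(\eta,\sigma)$ and $e:=f_{vv}K$. Now $\Theta=0$ and only the $(1,1)$ entry of $\Gamma$ is nonzero. Hence
\begin{align*}
(\p_t+f_{\rho v}\p_x)\eta+\sigma_x&\equiv0,\\
(\p_t+f_{\rho v}\p_x)\sigma+f_{\rho\rho}f_{vv}\eta_x-e\eta_{xxx}-(ke_x+2eK_x/K)\eta_{xx}&\equiv0 .
\end{align*}
Put $\cE_k:=\int\varpi(\sigma^2+f_{\rho\rho}f_{vv}\eta^2+e\eta_x^2)\,dx$ with $\varpi:=Ke^{k/2-1}$. After integration by parts, the only term of $\frac12\dot\cE_k$ that is not of the form allowed in \eqref{tri} is
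\[
\int\big(\varpi(ke_x+2eK_x/K)-2(\varpi e)_x\big)\sigma\eta_{xx}\,dx,
\]
and it vanishes by the choice of $\varpi$. \eop

\noindent\emph{Proof of Theorem \ref{Th:FPU}.} In the original variables, \eqref{FPU} is the restriction to the lattice of the system $\rho_t=\nabla_\e v$, $v_t=\nabla_\e\Phi'(\rho)$, where $\nabla_\e g(x):=(g(x+\e/2)-g(x-\e/2))/\e$. By Taylor's formula, $\nabla_\e g-g_x-\frac{\e^2}{24}g_{xxx}$ is a constant times $\e^4$ times an average of translates of $\p_x^5g$. So this system has the form \eqref{sys} with $B=A/24$, and (R) holds. Let $\rho_j^a$, $v_j^a$ be the lattice values of the family $u^a$ of Theorem \ref{Th:as}. The lattice values of its residual are $O(\e^\infty)$ in $\ell^2$.

The differences $\tilde\rho_j:=\rho_j-\rho_j^a$ and $\tilde v_j:=v_j-v_j^a$ solve an ordinary differential equation in $\ell^2$ with zero data. As long as they are small,
\[
\cE:=\sum_j\Big(\tfrac12\tilde v_j^2+\Phi(\rho_j)-\Phi(\rho_j^a)-\Phi'(\rho_j^a)\tilde\rho_j\Big)
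\]
is equivalent to the square of their $\ell^2$ norm. In the fast time, summation by parts gives
\[
\dot\cE=\sum_j\big(\Phi'(\rho_j)-\Phi'(\rho_j^a)-\Phi''(\rho_j^a)\tilde\rho_j\big)\dot\rho_j^a+O(\e^\infty)\cE^{1/2}\le Cm\,\cE+O(\e^\infty)\cE^{1/2}.
\]
By \eqref{slow}, $\cE=O(\e^\infty)$. Hence the solution exists on the whole interval and differs from $u^a$ by $O(\e^\infty)$. \eop

\section{Proof of Theorem \ref{Th:WW}}

The substitution $y=h\zeta$ maps the fluid domain onto the strip $\R\times(0,1)$. It transforms the equation in \eqref{Lap} into $\nabla\cdot\mathsf{P}\nabla\varphi=0$, where
\[
\nabla:=(\e\p_x,\p_\zeta),\qquad\mathsf{P}:=\begin{pmatrix}h&-\e\zeta h_x\\-\e\zeta h_x&(1+\e^2\zeta^2h_x^2)/h\end{pmatrix},\qquad\det\mathsf{P}=1 .
\]
The first of the following two lemmas is stated in the original variables.

\begin{Lemma}\label{Lem:WWexp}
The system \eqref{WW} has the form \eqref{sys} with $B=\left(\begin{smallmatrix}0&h^3/3\\0&0\end{smallmatrix}\right)$ and satisfies (R). If $u$ is admissible, then $\p_xM_\e[h]v\in\cA^{-2}$.
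\end{Lemma}

\emph{Proof.} Write $\varphi=\varphi|_{y=h}+\frac{\e^2}2(h^2-y^2)v_x+\e^4\varphi_2$. Then $\varphi_2$ vanishes on the surface, and
\begin{equation}\label{Mexp}
M_\e[h]v=hv+\frac{\e^2}3(h^3v_x)_x+\e^4\p_x\int_0^1h\varphi_2\,d\zeta .
\end{equation}
For all test functions $\theta$ vanishing at $\zeta=1$,
\begin{equation}\label{weak}
\iint\mathsf{P}\nabla\varphi_2\cdot\nabla\theta=\iint g\,\theta,\qquad g:=\tfrac h2\big((h^2v_x)_{xx}-\zeta^2h^2v_{xxx}\big).
\end{equation}
If $u$ is admissible, then $\mathsf{P}\in\cB^0$ is uniformly positive and $g\in\cA^{-8}$, uniformly in $\zeta$. Differentiate \eqref{weak} in $t$ and $x$, take for $\theta$ the same derivative of $\varphi_2$, and use Poincar\'e's inequality in $\zeta$. By induction on the order, $\varphi_2$ and $\nabla\varphi_2$ belong to $\cA^{-8}$, the norms being taken on the strip. The variations of $\mathsf{P}$ and $g$ in a direction $w\in\cA^{-5}$ lie in $\cB^{-5}$ and $\cA^{-14}$. By the same argument the variation of $\varphi_2$ lies in $\cA^{-14}$. This proves the last assertion, as well as (R) for the first equation.

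By \eqref{Mexp}, the quotient in the second equation equals $h^2v_x^2+\e^2g_1$, where $g_1\in\cA^{-10}$ and the variation of $g_1$ lies in $\cA^{-16}$. So (R) holds for this equation too. \eop

From now on we use the fast variables and write $M:=M_1[h]$.

\begin{Lemma}\label{Lem:M}
Assume that $\|h\|_{W^{1,\infty}}+\|1/h\|_{L^\infty}\le C_0$ and $h>0$. Then the following holds, with constants depending only on $C_0$.
\begin{itemize}
\item[(a)] $M:H^{-1/2}\to H^{1/2}$ is a symmetric isomorphism, and $\langle Mv,v\rangle$ is equivalent to $\|v\|_{H^{-1/2}}^2$. The operators $M^{\pm1}$ are smooth functions of $h\in W^{1,\infty}$ with bounded derivatives of each order.
\item[(b)] For $j\ge1$ the $j$-fold commutator of $M^{\pm1}$ with $\p_x$ has norm at most $C_j\|h_x\|_{W^{j,\infty}}$.
\item[(c)] For any function $\beta(x)$ and any $v\in H^\infty$,
\[
|\langle\beta v,\p_xMv\rangle|\le C\big(\|\beta_x\|_{L^\infty}+\|\beta\|_{L^\infty}\|h_x\|_{W^{1,\infty}}\big)\|v\|_{H^{-1/2}}^2 .
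\]
\end{itemize}
\end{Lemma}

\emph{Proof.} The number $\langle Mv,v\rangle$ is the minimum of $\iint\mathsf{P}\nabla\varphi\cdot\nabla\varphi$ under the condition $\varphi_x|_{\zeta=1}=v$. It is therefore comparable with its value for $h=1$, when $M$ is the Fourier multiplier $\tanh\xi/\xi$. The minimizer differs from the one for $h=1$ by a function vanishing at $\zeta=1$, and by the Lax--Milgram lemma this function depends smoothly on $\mathsf{P}\in L^\infty$. This proves (a). By translation invariance $[\p_x,M]$ is the derivative of $M$ with respect to $h$ in the direction $h_x$. So (b) follows from (a), the chain rule, and interpolation. Finally, Green's formula gives
\[
\langle\beta v,\p_xMv\rangle=-\iint\mathsf{P}\nabla\varphi\cdot\nabla(\beta\varphi_x)=\iint\Big(\tfrac12(\beta\mathsf{P})_x\nabla\varphi\cdot\nabla\varphi-\beta_x\varphi_x(\mathsf{P}\nabla\varphi)_1\Big),
\]
which implies (c). \eop

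\noindent\emph{Proof of Theorem \ref{Th:WW}.} By Lemma \ref{Lem:WWexp}, $\mu=\pm h_c^{5/2}/6$ and Theorem \ref{Th:as} applies. We use the notation of Section \ref{Sec:ham} and verify the hypotheses of Lemma \ref{Lem:NM}. In the fast variables $u^a-(1,0)$ and its derivatives are $O(\e^{-1/2})$ in $L^2$. By Lemma \ref{Lem:M},
\[
\|Mv\|_{H^{k+1/2}}\le C_k\sum_{j\le k}\|h\|_{W^{j+1,\infty}}\|v\|_{H^{k-j-1/2}},
\]
and analogous bounds hold for $M^{-1}$ and for the derivatives of $M$ with respect to $h$. These operators can thus be treated like products, and \eqref{N1} follows from the Leibniz rule and interpolation.

For $u=(h,v)=u^a+w$ define
\begin{equation}\label{coef}
\gamma:=\frac{h_xv-\p_xMv}{1+h_x^2},\qquad\beta:=v-\gamma h_x,\qquad\mathfrak{a}:=1+\gamma_t+\beta\gamma_x .
\end{equation}
For $w=0$, Lemma \ref{Lem:WWexp} shows that $\gamma$, as a function of the original variables, lies in $\e\cA^{-2}$. Hence $\gamma$ and all its fast derivatives are $O(m)$. For $|w|_{2k_0}\le\e^2$ those that we need change by $O(\e^{3/2})$. Consequently $\beta$ is bounded, while $\beta_x$ and $\mathfrak{a}-1$ are $O(m)$.

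In the equation $F'(w)z=g$ substitute $\eta:=z_1$ and $\omega:=z_2-(\gamma\eta)_x$. By Theorem \ref{Th:La}, the variation of $\p_xMv$ is $\p_x(\beta\eta+M\omega)$. The variation of the bracket in the second equation of \eqref{WW} is then $\eta+\beta\omega+\beta\gamma_x\eta+\gamma\,\p_x(\beta\eta+M\omega)$. So the linearized system becomes
\begin{equation}\label{linWW}
\eta_t+\p_x(\beta\eta+M\omega)=g_1,\qquad\omega_t+\p_x(\beta\omega+\mathfrak{a}\eta)=g_2-(\gamma g_1)_x=:\tilde g_2 .
\end{equation}
Let $\cE:=\langle\mathfrak{a}\eta,\eta\rangle+\langle M\omega,\omega\rangle$. In $\dot\cE$ the terms $\langle\mathfrak{a}\eta,\p_xM\omega\rangle$ and $\langle\p_x(\mathfrak{a}\eta),M\omega\rangle$ cancel. We have $M_t=O(m)$ by Lemma \ref{Lem:M}(a), and $\langle\p_x(\beta\omega),M\omega\rangle$ is estimated by Lemma \ref{Lem:M}(c). Therefore
\begin{equation}\label{basic}
\dot\cE\le Cm\,\cE+C\big(\|g_1\|+\|\tilde g_2\|_{H^{-1/2}}\big)\cE^{1/2}.
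\end{equation}

To estimate derivatives we take $W:=(\eta,M\omega)$ and $G:=(g_1,M\tilde g_2)$ in $\cH:=L^2\times H^{1/2}$. Then \eqref{linWW} reads $W_t+\mathsf{A}_1W_x+\mathsf{A}_0W=G$, where
\[
\mathsf{A}_1=\begin{pmatrix}\beta&1\\M\mathfrak{a}&M\beta M^{-1}\end{pmatrix},\qquad
\mathsf{A}_0=\begin{pmatrix}\beta_x&0\\M\mathfrak{a}_x&M[\p_x,\beta M^{-1}]-M_tM^{-1}\end{pmatrix}.
\]
By Lemma \ref{Lem:M} these operators are bounded on $\cH$, and $[\p_x,\mathsf{A}_1]$ has norm $O(m)$. Their $j$-fold commutators with $\p_x$ have norms $\lesssim1+|w|_{j+k_1-1}$ with a fixed $k_1$. Thus $\p_x^kW$ solves the same system with the right side $\p_x^kG-k[\p_x,\mathsf{A}_1]\p_x^kW$, plus commutators applied to $\p_x^jW$ with $j<k$. Applying \eqref{basic} to this system we get \eqref{tri}. As in the proof of Theorem \ref{Th:ham}, this gives the existence of $W$, the estimate \eqref{tame}, and then \eqref{N2}.

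Lemma \ref{Lem:NM} now yields a solution $u=u^a+w$ with $|w|_{2k_0}\le\e^2$. It inherits \eqref{outer} and \eqref{inner} from $u^a$, and the slope of its surface is $O(m)=O(\e^{3/7})$. \eop

\appendix
\section{Appendix: A Nash--Moser lemma}

We use the notation of Section \ref{Sec:ham}. The functions $w,z\in C^2(I,H^\infty)$ below vanish at the initial time, and $g\in C^1(I,H^\infty)$. The proof follows the scheme of \cite{SR}; we include it to keep track of the dependence on $\e$.

\begin{Lemma}\label{Lem:NM}
Assume that $[F(0)]_{k_0}=O(\e^\infty)$. Assume also that, whenever $|w|_{2k_0}\le\e^2$, one has for all $k\ge0$
\begin{equation}\label{N1}
[F(w)]_k\lesssim1+|w|_{k+k_0},\quad[F'(w)z]_{k_0}\lesssim|z|_{2k_0},\quad[F''(w)(z,z)]_{k_0}\lesssim|z|_{2k_0}^2,
\end{equation}
and that the equation $F'(w)z=g$ has a solution with
\begin{equation}\label{N2}
|z|_k\lesssim[g]_{k+k_0}+|w|_{k+k_0}[g]_{k_0}.
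\end{equation}
Then for all small $\e$ there is $w$ with $F(w)=0$ and $|w|_{2k_0}\le\e^2$.
\end{Lemma}

\emph{Proof.} Let $\theta_0:=\e^{-N}$ and $\theta_{j+1}:=\theta_j^{3/2}$, and let $\Pi_j$ be the projection onto the spatial frequencies $|\xi|\le\theta_j$. Starting from $w_0=0$, solve $F'(w_j)z_j=-F(w_j)$ and put $w_{j+1}:=w_j+\Pi_jz_j$. Set $a_j:=[F(w_j)]_{k_0}$ and $b_j:=1+|w_j|_{k+2k_0}$, where $k\geq2k_0$. As long as the iterates stay in the ball $|w|_{2k_0}\le\e^2$, we have $|z_j|_0\lesssim a_j$ and $|z_j|_k\lesssim b_j$. Together with Taylor's formula this gives
\[
|\Pi_jz_j|_{2k_0}\lesssim\theta_j^{2k_0}a_j,\qquad b_{j+1}\lesssim\theta_j^{2k_0}b_j,\qquad a_{j+1}\lesssim\theta_j^{2k_0-k}b_j+\theta_j^{4k_0}a_j^2 .
\]
Take $k=18k_0+6$, and then $N\ge3$ so large that the implied factors are at most $\theta_0/2$. For small $\e$ it follows by induction that
\[
a_j\le\theta_j^{-8k_0-2},\qquad b_j\le\theta_j^{4k_0+2},\qquad|\Pi_jz_j|_{2k_0}\le\theta_j^{-1}.
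\]
In particular the iterates remain in the ball, and they converge to a zero $w$ of $F$.

Now fix $\e$ and take any even $k\geq2k_0$. The recursion for $b_j$ still gives $b_j\le C(k,\e)\theta_j^{4k_0+2}$. By interpolation $|z_j|_{k/2}\le C(k,\e)\theta_j^{-2k_0}$, so the iterates converge in every norm. \eop

\section{Appendix: Two results quoted from the literature}

The first result is due to Bondareva and Shubin \cite{BS}; see also \cite[Appendix B]{KPST}. It is stated there for $q_t-6qq_x+q_{xxx}=0$, to which \eqref{KdV} reduces by the substitution $q(t,x)=-2U(12t,x)$.

\begin{Th}\label{Th:BS}
Let $\beta<1$, and let $U_0$ be a smooth real function with $\p_X^jU_0=O(|X|^{\beta-j})$ as $|X|\to\infty$ for all $j\geq0$. Then \eqref{KdV} has a global smooth solution with the initial data $U_0$ such that $\p_T^i\p_X^jU=O(|X|^{\beta-j})$ for all $i,j\geq0$, locally uniformly in $T$.
\end{Th}

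The second is the formula of Lannes \cite{La1}, \cite[Chapter 3]{La2} for the shape derivative of the Dirichlet--Neumann operator, which in our notation is $-\p_xM\p_x$.

\begin{Th}\label{Th:La}
Let $h-1,v,\eta\in H^\infty$ and $\inf h>0$, and define $\beta$ and $\gamma$ by \eqref{coef}. Then
\[
\frac{d}{d\tau}\Big|_{\tau=0}\p_xM_1[h+\tau\eta]v=\p_x\big(\beta\eta-M_1[h](\gamma\eta)_x\big).
\]
\end{Th}

\begin{thebibliography}{99}

\bibitem{Al1} S. Alinhac, \emph{Blowup for nonlinear hyperbolic equations}, Birkh\"auser, 1995

\bibitem{Al2} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math., \textbf{145}(2001), 597--618

\bibitem{AL} B. Alvarez-Samaniego, D. Lannes, \emph{Large time existence for 3D water-waves and asymptotics}, Invent. Math., \textbf{171}(2008), 485--541

\bibitem{ACG} J. Anderson, S. Chaturvedi, C. Graham, \emph{Shock formation in 1D conservation laws I: Inviscid structure; II: Vanishing viscosity}, arXiv:2506.17148, arXiv:2506.17156

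\bibitem{BDD} S. Benzoni-Gavage, R. Danchin, S. Descombes, \emph{Well-posedness of one-dimensional Korteweg models}, Electron. J. Differential Equations, 2006, no. 59

\bibitem{BS} I. Bondareva, M. Shubin, \emph{Equations of Korteweg--de Vries type in classes of increasing functions}, J. Soviet Math., \textbf{51}(1990), 2323--2332

\bibitem{ChG} S. Chaturvedi, C. Graham, \emph{The inviscid limit of viscous Burgers at nondegenerate shock formation}, arXiv:2204.01170

\bibitem{Cl} T. Claeys, \emph{Asymptotics for a special solution to the second member of the Painlev\'e I hierarchy}, J. Phys. A, \textbf{43}(2010), 434012

\bibitem{CG1} T. Claeys, T. Grava, \emph{Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann--Hilbert approach}, Comm. Math. Phys., \textbf{286}(2009), 979--1009

\bibitem{CG2} T. Claeys, T. Grava, \emph{The KdV hierarchy: universality and a Painlev\'e transcendent}, IMRN, 2012, 5063--5099

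\bibitem{CV1} T. Claeys, M. Vanlessen, \emph{The existence of a real pole-free solution of the fourth order analogue of the Painlev\'e I equation}, Nonlinearity, \textbf{20}(2007), 1163--1184

\bibitem{CV2} T. Claeys, M. Vanlessen, \emph{Universality of a double scaling limit near singular edge points in random matrix models}, Comm. Math. Phys., \textbf{273}(2007), 499--532

\bibitem{CKS} W. Craig, T. Kappeler, W. Strauss, \emph{Gain of regularity for equations of KdV type}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, \textbf{9}(1992), 147--186

\bibitem{Du1} B. Dubrovin, \emph{On Hamiltonian perturbations of hyperbolic systems of conservation laws, II: universality of critical behaviour}, Comm. Math. Phys., \textbf{267}(2006), 117--139

\bibitem{Du2} B. Dubrovin, \emph{On universality of critical behaviour in Hamiltonian PDEs}, Amer. Math. Soc. Transl. Ser. 2, \textbf{224}(2008), 59--109

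\bibitem{DGKM} B. Dubrovin, T. Grava, C. Klein, A. Moro, \emph{On critical behaviour in systems of Hamiltonian partial differential equations}, J. Nonlinear Sci., \textbf{25}(2015), 631--707

\bibitem{GGM} L. Gassot, P. G\'erard, P. D. Miller, \emph{An explicit formula for the solution of the Benjamin--Ono equation and its applications}, arXiv:2610.00770

\bibitem{Go} J. Goodman, \emph{Nonlinear asymptotic stability of viscous shock profiles for conservation laws}, Arch. Rational Mech. Anal., \textbf{95}(1986), 325--344

\bibitem{Gr} E. Grenier, \emph{Semiclassical limit of the nonlinear Schr\"odinger equation in small time}, Proc. Amer. Math. Soc., \textbf{126}(1998), 523--530

\bibitem{GP} A. Gurevich, L. Pitaevskii, \emph{Nonstationary structure of a collisionless shock wave}, Sov. Phys. JETP, \textbf{38}(1974), 291--297

\bibitem{Ig} T. Iguchi, \emph{A shallow water approximation for water waves}, J. Math. Kyoto Univ., \textbf{49}(2009), 13--55

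\bibitem{Il} A. Il'in, \emph{Matching of asymptotic expansions of solutions of boundary value problems}, Amer. Math. Soc., 1992

\bibitem{KPST} T. Kappeler, P. Perry, M. Shubin, P. Topalov, \emph{Solutions of mKdV in classes of functions unbounded at infinity}, arXiv:math/0601237

\bibitem{KS} V. Kudashev, B. Suleimanov, \emph{A soft mechanism for the generation of dissipationless shock waves}, Phys. Lett. A, \textbf{221}(1996), 204--208

\bibitem{La1} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc., \textbf{18}(2005), 605--654

\bibitem{La2} D. Lannes, \emph{The water waves problem: mathematical analysis and asymptotics}, Amer. Math. Soc., 2013

\bibitem{MR} D. Masoero, A. Raimondo, \emph{Semiclassical limit for generalized KdV equations before the gradient catastrophe}, Lett. Math. Phys., \textbf{103}(2013), 559--583

\bibitem{SR} X. Saint Raymond, \emph{A simple Nash--Moser implicit function theorem}, Enseign. Math., \textbf{35}(1989), 217--226

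\bibitem{Sh} M. Shubin, \emph{Pseudodifferential operators and spectral theory}, second edition, Springer-Verlag, 2001

\bibitem{Su} B. Suleimanov, \emph{Solution of the Korteweg--de Vries equation which arises near the breaking point in problems with a slight dispersion}, JETP Lett., \textbf{58}(1993), 849--854

\bibitem{TZ} B. Texier, K. Zumbrun, \emph{Nash--Moser iteration and singular perturbations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, \textbf{28}(2011), 499--527

\end{thebibliography}
\end{document}
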